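\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exa}[Def]{Example}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\Id}{\operatorname{I}}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title[Symmetric matrices and real closed Arf rings]{Eigenvalues of symmetric matrices and real closed Arf rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

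\begin{document}

\begin{abstract}
We determine, for every commutative ring $A$, the monic polynomials that divide the characteristic polynomial of a symmetric matrix over $A$. They are those that split under all homomorphisms from $A$ to certain local rings, which we call real closed Arf rings. This solves the problem studied by Bass, Estes and Guralnick of describing the eigenvalues of symmetric matrices over an integral domain. Over every regular ring the criterion reduces to real-rootedness. As applications, every monic hyperbolic form with integer coefficients divides the determinant of a monic pencil of symmetric integer matrices, of a size that depends only on the degree and the number of variables, and we characterize the factors of dispersion polynomials of periodic graphs.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be an integral domain, $\Omega$ an algebraically closed field containing $A$, and $\bar A$ the integral closure of $A$ in $\Omega$. We write $\fE(A)\subseteq\bar A$ for the set of eigenvalues of symmetric matrices over $A$. The aim of this article is to determine $\fE(A)$ for every $A$.

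There is a classical necessary condition. A monic polynomial over a ring is a \emph{real zero polynomial} if it splits into linear factors under every homomorphism to a real closed field $R$. Likewise, $\theta\in\bar A$ is \emph{totally real} if for every homomorphism $A\to R$ all residue fields of $A[\theta]\otimes_AR$ are equal to $R$. The set $A^{\rm Re}$ of these elements contains $\fE(A)$. The equality $\fE(A)=A^{\rm Re}$ goes back to Krakowski \cite{Kra} for fields and to Estes \cite{Estes} for $A=\Z$. Bass, Estes and Guralnick \cite{BEG} proved it for Dedekind domains and for domains in which $-1$ is a sum of squares. They also found a noetherian factorial domain for which it fails. Over an arbitrary ring, Kummer \cite{Kum16} gave a sufficient condition: a real zero polynomial whose roots remain simple under all homomorphisms $A\to R$ divides the characteristic polynomial of a symmetric matrix.

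We obtain a condition that is both necessary and sufficient by testing in a larger class of rings. Let $V$ be a valuation ring of an algebraically closed field. We call a proper subring $S$ of $V$ a \emph{real closed Arf ring} if for every nonzero $x\in S$ the set
\[
 (S:x)=\{u\in V:\ xu\in S\}
\]
is either $V$ or a henselian local ring with real closed residue field that is dominated by $V$. When $V$ is a field, these rings are real closed fields. Another example is $\R+\R t^2+t^4V$, where $V$ is the valuation ring of the complex Puiseux series in $t$.

\begin{Thm*}
Let $A$ be a commutative ring. A monic polynomial $f\in A[X]$ divides the characteristic polynomial of a symmetric matrix over $A$ if and only if $f$ splits into linear factors under every homomorphism from $A$ to a real closed Arf ring.
\end{Thm*}

For a domain, $\fE(A)$ is the intersection of $\bar A$ with all real closed Arf rings between $A$ and $\Omega$. This parallels Krull's description of $\bar A$ by valuation rings. The criterion can be used for computations. For example, the powers of $t$ that are eigenvalues of symmetric matrices over a numerical semigroup ring are given by the Arf closure of the semigroup (Example \ref{ex:semigroup}). Valuations of higher rank cannot be avoided: on a singular real surface, membership in $\fE(A)$ need not be detected by curves (Example \ref{ex:surface}).

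If there are no singularities, the new test rings impose no new conditions. This extends the theorem of Bass, Estes and Guralnick on Dedekind domains to all dimensions.

\begin{Cor*}
Let $A$ be a regular domain or a polynomial ring over a Pr\"ufer domain. Then $\fE(A)=A^{\rm Re}$.
\end{Cor*}

There is also a version for hyperbolic forms, with a bound on the size that does not depend on the coefficients.

\begin{Cor*}
For all $n,d\geq1$ there is an $r$ with the following property. Let $f\in\Z[x_1,\ldots,x_n,X]$ be homogeneous of degree $d$ and monic in $X$, and suppose that $f(a,X)$ has only real roots for all $a\in\R^n$. Then $f$ divides $\det(X\Id_r-x_1M_1-\ldots-x_nM_n)$ for some symmetric integer matrices $M_j$ of size $r$.
\end{Cor*}

The same holds with $\R$ in place of $\Z$. For $n=1$ the corollary is Kummer's result \cite{Kum16}, where $r=9d$; our $r$ is not explicit. Over $\R$, the case $n=2$ holds without an extra factor by Helton and Vinnikov \cite{HV}, see also \cite{Han}. For general $n$ the existence of a real pencil was proved for strictly hyperbolic forms in \cite{Kum17}, and the hyperbolicity cones of these forms were recently shown to be spectrahedral \cite{KN}. We do not control the extra factor. In general it can neither be a power of $f$ \cite{Bra} nor preserve the hyperbolicity cone \cite{Ope}. A further application extends Estes's characterization of the eigenvalues of finite graphs to periodic graphs (Corollary \ref{cor:graphs}).

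The proof of the main theorem studies the element $\theta\otimes1-1\otimes\theta$ in $V\otimes_AV$, up to multiplication by sums of tensors $e\otimes e$. Without these multipliers one obtains the strict closure of Zariski and Lipman \cite{Lip}, whose relation to the rings of Arf \cite{Arf} motivated our definition. The passage from sums of squares to symmetric matrices is modeled on \cite{Kum16,Kum17}; Hermitian squares on a complex variety are also the main tool of \cite{KN}. Separating roots by translating, rescaling and blowing up is a standard method of perturbation theory, see in particular \cite{KP}.

\section{Preliminaries}

All rings are commutative with $1$, and $\Sym_n(A)$ is the set of symmetric $n\times n$ matrices over $A$. The letter $\Omega$ always stands for an algebraically closed field. The maximal ideal of a local ring $O$ is $\fm_O$, and the valuation belonging to a valuation ring is written $v$. A field is \emph{real} if it can be ordered, and a prime ideal is \emph{real} if its residue field is. If $F,G$ are $A$-submodules of $\Omega$, then $FG$ is the submodule generated by all products.

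We use the following facts on valuations \cite[\S10]{Mat}. If $I$ is a proper ideal of a subring $A\subseteq\Omega$, there is a valuation ring $V$ of $\Omega$ with $A\subseteq V$ and $I\subseteq\fm_V$. The set of valuation rings of $\Omega$ containing $A$ is quasi-compact in the topology generated by the sets $\{V:\ u\in V\}$, $u\in\Omega$.

For real algebra we refer to \cite{BCR}. A monic polynomial $f$ over a real closed field splits if and only if the principal minors of the B\'ezout matrix of $f$ and $f'$ are nonnegative. By the Positivstellensatz \cite[\S4.4]{BCR}, a monic $f\in A[X]$ is therefore a real zero polynomial if and only if each such minor $a$ satisfies an identity
\begin{equation}\label{eq:certificate}
 sa=a^{2k}+s'\qquad\text{with $k\geq0$ and sums of squares $s,s'\in A$.}
\end{equation}

\begin{Lem}\label{lem:specialize}
Let $O$ be a valuation ring with field of fractions $K$ and residue field $k$, and let $x=(x_1,\ldots,x_n)$ with $n\geq0$. If a monic $f\in O[x][X]$ is a real zero polynomial over $K[x]$, then its reduction is a real zero polynomial over $k[x]$.
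\end{Lem}

\begin{proof}
By the Baer--Krull theorem, any ordering of $k$ lifts to an ordering of $K$ for which $O$ is convex. Let $R$ be the real closure. The convex hull $O'$ of $O$ in $R$ is a valuation ring whose residue field $k'$ is a real closed extension of the ordered field $k$. For $a\in O'^n$ the polynomial $f(a,X)$ splits over $R$, hence over $O'$. So the reduction of $f$ splits at every point of $k'^n$. By Tarski's transfer principle the same is true over every real closed extension of the ordered field $k$.
\end{proof}

\begin{Rem}\label{rem:arf}
Let $S\subseteq V$ be a real closed Arf ring. Then $S=(S:1)$ is a henselian local ring with real closed residue field, and in particular $\Q\subseteq S$. For nonzero $x\in S$ and $y\in(S:x)$ we have
\[
 ((S:x):y)=(S:xy).
\]
Hence $(S:x)$ is either $V$ or again a real closed Arf ring, and $(S:x)\subseteq(S:x')$ whenever $0\neq x'\in S\cap xV$. The requirement that $(S:x)$ be a ring is Arf's condition: $yz/x\in S$ for all $y,z\in S\cap xV$.
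\end{Rem}

\begin{Rem}\label{rem:hensel}
Let $S$ be a local ring dominated by $V$ that contains a proper ideal $I$ of $V$, where $V$ is a valuation ring of $\Omega$. If $S/I$ is henselian, then so is $S$. Indeed, a simple root of the reduction of a monic $g\in S[X]$ lifts to some $u\in S$ with $g(u)\in I$. Write $g(u)=\prod_j(u-u_j)$ with the roots $u_j\in V$ of $g$. All factors but one, say $u-u_1$, are units of $V$. Thus $u_1\in u+I\subseteq S$.
\end{Rem}

The next result is needed only in Section \ref{sec:realzero}. See \cite[Thm.~3.69]{Kol} for a proof.

\begin{Thm}[Hironaka's order reduction]\label{thm:hironaka}
Let $Y_0$ be a smooth variety over $\Q$, let $\cI_0\neq0$ be an ideal sheaf on $Y_0$ and let $m\geq1$. There are smooth varieties $Y_1,\ldots,Y_r$ with ideal sheaves $\cI_1,\ldots,\cI_r$ such that the following holds. For $i<r$ the variety $Y_{i+1}$ is the blow-up of $Y_i$ along a smooth center with ideal sheaf $\cL_i$, and
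\[
 \cI_i\subseteq\cL_i^m,\qquad \cI_i\cO_{Y_{i+1}}=\cL_i^m\cdot\cI_{i+1}.
\]
Moreover, $\cI_r$ has order less than $m$ at every point of $Y_r$.
\end{Thm}

\section{A local-global principle}\label{sec:localglobal}

In this section $A$ is a subring of $\Omega$. We show that being an eigenvalue of a symmetric matrix can be checked one valuation ring at a time. In order to cover linear pencils as well, we prescribe a nonzero finitely generated $A$-submodule $W\subseteq\Omega$ in which the entries must lie. The main theorem only needs $W=A$.

\begin{Def}
Let $V$ be a valuation ring of $\Omega$ and $B\subseteq V$ a subring. An element $\theta\in\Omega$ is \emph{balanced in $V$ over $B$} if $\theta\in V$ and there are $e_1,\ldots,e_m\in V$ with $e_1=1$ such that
\[
 \sum_i\theta e_i\otimes e_i=\sum_ie_i\otimes\theta e_i\qquad\text{in }V\otimes_BV.
\]
\end{Def}

\begin{Exa}\label{ex:balanced}
Every eigenvalue $\theta$ of a symmetric matrix $(m_{ij})$ over $B$ is balanced in $V$ over $B$. It lies in $V$ because it is integral over $B$. Divide an eigenvector $e$ by an entry of least value. Then both sides of the required equation are equal to $\sum_{i,j}m_{ij}\,e_i\otimes e_j$.
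\end{Exa}

For an $A$-submodule $E\subseteq\Omega$ let $D(E)$ be the subgroup of $WE\otimes_AE$ generated by the elements $we\otimes e'+we'\otimes e$ with $w\in W$ and $e,e'\in E$.

\begin{Lem}\label{lem:matrix}
Let $E=Ae_1+\ldots+Ae_n$ be a nonzero submodule of $\Omega$ and let $\theta\in\Omega$. Suppose that $\theta E\subseteq WE$ and $\sum_i\theta e_i\otimes e_i\in D(E)$. Then $\theta$ is an eigenvalue of a symmetric matrix with entries in $W$.
\end{Lem}

\begin{proof}
Let $e$ be the column vector with entries $e_i$. Expanding in the generators, we get a symmetric matrix $M=(m_{ij})$ with entries in $W$ such that $\sum_i\theta e_i\otimes e_i=\sum_{i,j}m_{ij}e_j\otimes e_i$. So the vector $\theta e-Me\in(WE)^n$ lies in the kernel of $WE\otimes_AA^n\to WE\otimes_AE$. Since the tensor product is right exact,
\[
 \theta e-Me=\sum_ky_kz_k\qquad\text{with } y_k\in WE,\ z_k\in A^n,\ z_k^te=0.
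\]
Write $y_k=w_k^te$ with $w_k\in W^n$. The matrix $M+\sum_k(z_kw_k^t+w_kz_k^t)$ is symmetric, has entries in $W$ and sends $e$ to $\theta e$.
\end{proof}

The following is a standard fact on integral dependence.

\begin{Lem}\label{lem:reduction}
Let $U\subseteq G$ be nonzero finitely generated $A$-submodules of $\Omega$ such that $UV=GV$ for all valuation rings $V\supseteq A$ of $\Omega$. Then $UN=GN$ for some nonzero finitely generated $A$-submodule $N\subseteq\Omega$.
\end{Lem}

\begin{proof}
Let $g_1,\ldots,g_s$ be nonzero generators of $G$. The set $U/g_j$ generates the unit ideal of $A[G/g_j]$, since otherwise some valuation ring $V\supseteq A$ would satisfy $U/g_j\subseteq\fm_V$ and so $g_j\notin UV$. The ring $A[G/g_j]$ is the increasing union of the modules $(G/g_j)^l$. Hence there is an $l$ with $g_j^{l+1}\in UG^l$ for all $j$. Every product of $sl+1$ generators contains some $g_j^{l+1}$, so we can take $N=G^{sl}$.
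\end{proof}

\begin{Thm}\label{thm:localglobal}
An element $\theta\in\Omega$ is an eigenvalue of a symmetric matrix with entries in $W$ if and only if for every valuation ring $V\supseteq A$ of $\Omega$ there is a $w\in W$ with $WV=wV$ such that $\theta/w$ is balanced in $V$ over $A[W/w]$.
\end{Thm}

\begin{proof}
The condition is necessary by Example \ref{ex:balanced}. Assume that it holds.

We first consider a single $V$ and put $t=\theta/w$. The kernel of $V\otimes_AV\to V\otimes_{A[W/w]}V$ is the ideal generated by the elements $u\otimes1-1\otimes u$ with $u\in W/w$. So there are $e_i,b_k,c_k\in V$ and $u_k\in W/w$ with $e_1=1$ and
\begin{equation}\label{eq:relation}
 \sum_i(te_i\otimes e_i-e_i\otimes te_i)=\sum_k(u_kb_k\otimes c_k-b_k\otimes u_kc_k)
\end{equation}
in $V\otimes_AV$. Tensor products commute with direct limits. Therefore \eqref{eq:relation} already holds in $F\otimes_AF$ for some finitely generated $A$-submodule $F\subseteq V$ that contains all of its tensor factors. In particular $1\in F$. We claim that for every $A$-submodule $E\subseteq\Omega$ and every $g\in\Omega$,
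\begin{equation}\label{eq:claim}
 gF\subseteq E\quad\Longrightarrow\quad 2\sum_i\theta ge_i\otimes ge_i\in D(E).
\end{equation}
To see this, apply to \eqref{eq:relation} the map
\[
 \mu\colon F\otimes_AF\to(WE\otimes_AE)/D(E),\qquad b\otimes c\mapsto wgb\otimes gc,
\]
which satisfies $\mu(b\otimes c)=-\mu(c\otimes b)$. The left side becomes the class of $2\sum_i\theta ge_i\otimes ge_i$. The $k$th term on the right becomes the class of $(wu_k)gb_k\otimes gc_k+(wu_k)gc_k\otimes gb_k$, which is zero because $wu_k\in W$. This proves \eqref{eq:claim}.

By quasi-compactness there are finitely many of these modules, say $F_1,\ldots,F_s$ with elements $e_{j,i}\in F_j$, such that every valuation ring $V\supseteq A$ contains one of them. Put
\[
 G=F_1\cdots F_s,\qquad G_j=\prod_{l\neq j}F_l,\qquad U=G_1+\ldots+G_s\subseteq G,
\]
where an empty product is $A$. If $F_j\subseteq V$, then $F_jV=V$, and hence $GV=G_jV=UV$. By hypothesis we also have $(W+A\theta)V=WV$ for all $V$. Apply Lemma \ref{lem:reduction} to both inclusions and multiply the two resulting modules. This gives a nonzero finitely generated module $N$ with
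\[
 GN=UN\qquad\text{and}\qquad\theta N\subseteq WN.
\]
Let $E=GN$. Then $\theta E\subseteq WE$ and $E=\sum_jG_jN$.

For each $j$ let $g$ run through a finite set of generators of $G_jN$, so that $gF_j\subseteq E$. Form the list of all products $ge_{j,i}$, each taken twice. It generates $E$ because $e_{j,1}=1$, and by \eqref{eq:claim} it satisfies the hypothesis of Lemma \ref{lem:matrix}.
\end{proof}

\begin{Cor}\label{cor:balanced}
We have $\theta\in\fE(A)$ if and only if $\theta$ is balanced over $A$ in every valuation ring $V\supseteq A$ of $\Omega$.
\end{Cor}

\begin{proof}
Use Example \ref{ex:balanced}, and Theorem \ref{thm:localglobal} with $W=A$ and $w=1$.
\end{proof}

\section{Real closed Arf rings}\label{sec:arf}

We begin with the necessity of our criterion.

\begin{Lem}\label{lem:spectral}
Let $S\subseteq V$ be a real closed Arf ring. All eigenvalues of a matrix $M\in\Sym_n(S)$ lie in $S$.
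\end{Lem}

\begin{proof}
We use induction on $n$, for all $S$ at once. After subtracting a scalar matrix we may assume that the upper left entry of $M$ is zero, and then that $M\neq0$. Let $x$ be an entry of least value, $S'=(S:x)$ and $M'=M/x\in\Sym_n(S')$. It suffices to show that the eigenvalues of $M'$ lie in $S'$. This is clear if $S'=V$.

Otherwise $S'$ is a real closed Arf ring. The reduction of $M'$ is a symmetric matrix over a real closed field and is not scalar, so it has at least two distinct eigenvalues in this field. By Hensel's lemma the characteristic polynomial of $M'$ is a product $gh$ of two nonconstant comaximal monic polynomials over $S'$. Hence
\[
 S'^n=\ker g(M')\oplus\ker h(M'),
\]
and both summands are free of rank less than $n$. They are orthogonal, since the two projections are polynomials in $M'$ and thus symmetric. Every unit of $S'$ with positive residue is a square, so the Gram--Schmidt process gives an orthonormal basis of each summand. In these bases $M'$ consists of two smaller symmetric blocks over $S'$, to which the induction hypothesis applies.
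\end{proof}

For the converse we construct real closed Arf rings as equalizers.

\begin{Lem}\label{lem:equalizer}
Let $V$ be a valuation ring of $\Omega$, let $O$ be a local ring, and let $\varphi_1,\varphi_2\colon V\to O$ be ring homomorphisms, at least one of which is local. Suppose that $1+\sum_i\varphi_1(e_i)\varphi_2(e_i)$ is a unit for all $e_1,\ldots,e_m\in V$. Then
\[
 S=\{u\in V:\ \varphi_1(u)=\varphi_2(u)\}
\]
is a real closed Arf ring.
\end{Lem}

\begin{proof}
Let $0\neq x\in S$ and let $I\subseteq O$ be the annihilator of $\varphi_1(x)=\varphi_2(x)$. Then $(S:x)$ is the equalizer of the two induced maps $V\to O/I$. If $I=O$, this is $V$. If $I\neq O$, the induced maps again satisfy the hypotheses of the lemma. So it suffices to show that $S$ itself is a henselian local ring dominated by $V$ with real closed residue field. This also implies $S\neq V$.

If an element of $S$ is a unit of $V$, then its inverse lies in $S$. Thus $S$ is local and dominated by $V$. The common restriction $S\to O$ of $\varphi_1$ and $\varphi_2$ is local and sends every element $1+\sum s_i^2$ to a unit. Hence the residue field $k$ of $S$ is real.

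Let $\bar S\subseteq V$ be the integral closure of $S$ in $\Omega$. For $j=1,2$ the prime ideal $\bar S\cap\varphi_j^{-1}(\fm_O)$ lies over $\fm_S$, so it is maximal. It is contained in $\bar S\cap\fm_V$ and therefore equal to it. The field $\bar k=\bar S/(\bar S\cap\fm_V)$ is an algebraic closure of $k$, and $\varphi_1,\varphi_2$ induce $k$-embeddings $\iota_1,\iota_2\colon\bar k\to O/\fm_O$. Both have as image the algebraic closure of $k$ in $O/\fm_O$. So $\iota_2=\iota_1\circ\tau$ for some $\tau\in\operatorname{Gal}(\bar k/k)$.

Now let $g\in S[X]$ be monic and let $\alpha\in\bar k$ be a simple root of its reduction with $\tau(\alpha)=\alpha$. Since $g$ splits over $\bar S$, it has a root $u\in\bar S$ with residue $\alpha$. The elements $\varphi_1(u)$ and $\varphi_2(u)$ are roots of the same polynomial over the local ring $O$ and lift the same simple root. Thus they are equal, that is, $u\in S$.

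Taking $\alpha\in k$, we see that $S$ is henselian. Taking for $g$ a lift of the minimal polynomial of $\alpha$, we see that $k$ is the fixed field of $\tau$. Hence $\operatorname{Gal}(\bar k/k)$ is topologically generated by $\tau$ and is abelian. A real closure $R\subseteq\bar k$ of $k$ is then a Galois extension of $k$. But $R$ has no nontrivial automorphism over $k$, so $k=R$.
\end{proof}

\begin{Lem}\label{lem:separate}
Let $V$ be a valuation ring of $\Omega$, let $A\subseteq V$ be a subring, and suppose that $\theta\in V$ is not balanced in $V$ over $A$. Then there is a real closed Arf ring $S$ with $A\subseteq S\subseteq\Omega$ and $\theta\notin S$.
\end{Lem}

\begin{proof}
The valuation rings of $\Omega$ that contain $V$ and in which $\theta$ is not balanced over $A$ form a chain. Since tensor products commute with direct limits, their union is again such a ring. We replace $V$ by this union. Then $\theta$ is balanced in $V[1/a]$ for every nonzero $a\in\fm_V$.

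Let $T=V\otimes_AV$, and let $P\subseteq T$ be the set of finite sums of tensors $e\otimes e$. It is closed under addition and multiplication. Let $J\subseteq T$ be the annihilator of $\theta\otimes1-1\otimes\theta$. Our assumption says that $J\cap(1+P)=\emptyset$. We claim that even the larger ideal
\[
 J'=J+\sum_{a\in\fm_V}(a\otimes a)T
\]
does not meet $1+P$.

Suppose that $h\in J'\cap(1+P)$. The principal ideals of $V$ form a chain, so $h\equiv c\,(a\otimes a)$ modulo $J$ for some $c\in T$ and a single nonzero $a\in\fm_V$. We have $V[1/a]\otimes_AV[1/a]=T[1/(a\otimes a)]$, and $\theta$ is balanced in $V[1/a]$. Clearing denominators gives $l\geq1$ and $g\in P$ such that
\[
 b\otimes b+g\in J,\qquad\text{where } b=a^l.
\]
Let $\sigma$ be the automorphism of $T$ that exchanges the two factors. It fixes $h$ and preserves $J$, so $2h^l\equiv(c^l+\sigma(c^l))(b\otimes b)$ modulo $J$. The identity
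\[
 e\otimes e'+e'\otimes e=(e+e')\otimes(e+e')-e\otimes e-e'\otimes e'
\]
shows that $c^l+\sigma(c^l)=p-q$ with $p,q\in P$. Consequently
\[
 2h^l+q\,(b\otimes b)+pg\equiv p\,(b\otimes b+g)\equiv0\pmod J.
\]
The left side lies in $1+P$. This contradiction proves the claim.

As $1+P$ is multiplicatively closed, there is a prime ideal $\fq\supseteq J'$ disjoint from it. Let $O=T_\fq$, $\varphi_1(u)=u\otimes1$ and $\varphi_2(u)=1\otimes u$. For all $a\in\fm_V$ we have $\varphi_1(a)\varphi_2(a)\in\fm_O$. So $\fm_V$ is the union of the two ideals $\varphi_j^{-1}(\fm_O)$, and hence equal to one of them. By Lemma \ref{lem:equalizer} the equalizer $S$ of $\varphi_1$ and $\varphi_2$ is a real closed Arf ring. It contains $A$, and $\theta\notin S$ because $J\subseteq\fq$.
\end{proof}

\begin{Thm}\label{thm:domain}
Let $A$ be a subring of $\Omega$. An element $\theta\in\bar A$ lies in $\fE(A)$ if and only if it lies in every real closed Arf ring $S$ with $A\subseteq S\subseteq\Omega$.
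\end{Thm}

\begin{proof}
One direction is Lemma \ref{lem:spectral}. If $\theta\in\bar A\setminus\fE(A)$, then by Corollary \ref{cor:balanced} there is a valuation ring $V\supseteq A$ in which $\theta$ is not balanced. Since $\theta\in\bar A\subseteq V$, Lemma \ref{lem:separate} applies.
\end{proof}

\begin{Thm}\label{thm:main}
Let $A$ be a ring. A monic $f\in A[X]$ divides the characteristic polynomial of a symmetric matrix over $A$ if and only if it splits into linear factors under every homomorphism from $A$ to a real closed Arf ring.
\end{Thm}

\begin{proof}
The condition is necessary by Lemma \ref{lem:spectral}. For the converse, note that the characteristic polynomials of symmetric matrices over $A$ form a multiplicatively closed subset of $A[X]$. If it does not meet the ideal $(f)$, then it does not meet some prime ideal $\fp\supseteq(f)$. Embed $A[X]/\fp$ into an algebraically closed field $\Omega$, and let $A'$ and $\theta$ be the images of $A$ and $X$. Then $\theta$ is integral over $A'$. Since symmetric matrices over $A'$ lift to $A$, we have $\theta\notin\fE(A')$. Theorem \ref{thm:domain} gives a real closed Arf ring $A'\subseteq S\subseteq\Omega$ with $\theta\notin S$. As $\theta$ is a root of the image of $f$, this image does not split over $S$.
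\end{proof}

We illustrate the criterion on two classes of singular rings.

\begin{Exa}\label{ex:semigroup}
Let $H\subseteq\Z_{\geq0}$ be a submonoid with finite complement and $A=\Z[t^h:h\in H]$. The \emph{Arf closure} $H'$ of $H$ is the smallest monoid containing $H$ such that $b+c-a\in H'$ for all $a,b,c\in H'$ with $a\leq b,c$. We claim that for $m\geq0$,
\[
 t^m\in\fE(A)\iff m\in H'.
\]
If $S\subseteq V$ is a real closed Arf ring containing $A$, then $t\in V$, and Arf's condition gives $t^m\in S$ for all $m\in H'$. Conversely, choose $N\geq1$ such that $H'$ contains all integers $\geq N$. Let $V$ be the valuation ring of the complex Puiseux series in $t$ and $S=\sum_{h\in H'}\R t^h+t^NV$. If $x\in S$ has order $a<N$, then
\[
 (S:x)=\sum_{h\in H',\,h\geq a}\R t^{h-a}+t^{N-a}V.
\]
This is a local ring with residue field $\R$, and it is henselian by Remark \ref{rem:hensel}. For all other $x\neq0$ we have $(S:x)=V$. So $S$ is a real closed Arf ring, and $t^m\notin S$ for $m\notin H'$.
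\end{Exa}

\begin{Exa}\label{ex:surface}
In $\R[x,s]$ put $t=x^3s$, and consider
\[
 A=\R[x,\,s^9,\,t^5,\,t^7,\,xt^8],\qquad\theta=t^8.
\]
The ring $\R[x,s]$ is integral over $A$. We claim that $\theta\notin\fE(A)$, although for every nonzero prime ideal $\fp$ of $\R[x,s]$ the image of $\theta$ lies in $\fE(A/(A\cap\fp))$.

Let $O=\R[[x]]$, and let $V$ be an extension of the valuation ring $O+s\,\R((x))[[s]]$ to an algebraic closure of $\R((x))((s))$. Then $0<kv(x)<v(s)$ for all $k\geq1$. The ring
\[
 S=O+Ot^5+Ot^7+xt^8V
\]
contains $A$ but not $\theta$. An element $u\in S\setminus xt^8V$ has the value of $x^k$, $x^kt^5$ or $x^kt^7$ for some $k\geq0$, and $(S:u)$ is, respectively,
\[
 O+x^{-k}(Ot^5+Ot^7+xt^8V),\qquad O+x^{-k}(Ot^2+xt^3V),\qquad O+x^{1-k}tV.
\]
Modulo the ideal of $V$ appearing as the last summand, each of these rings is an extension of $O$ by an ideal of square zero. By Remark \ref{rem:hensel}, $S$ is a real closed Arf ring. Thus $\theta\notin\fE(A)$.

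Now work modulo $\fp$, and let $S\subseteq V$ be any real closed Arf ring containing the image of $A$. If $t=0$ or $x$ is a unit of $V$, then $\theta\in S$. Otherwise $v(t)=\lambda v(x)$ for a rational number $\lambda\geq3$, because $s\in V$, the valuation is trivial on $\R$, and the transcendence degree is at most one. Put $k=\lfloor5\lambda\rfloor$, $l=\lfloor2\lambda\rfloor$ and $S'=(S:t^7)$. The elements $a=t^5/x^k\in(S:x^k)$ and $b=t^2/x^l\in(S:t^5x^l)$ lie in $S'$ by Remark \ref{rem:arf}. Since $x/b$ lies in the ring $(S':b)$, we get $x^3/b^2\in S'$. Finally $k-2l>\lambda-1\geq2$, so $t=a\,x^{k-2l-3}\cdot x^3/b^2\in S'$. This means $\theta\in S$.
\end{Exa}

\section{Real zero polynomials}\label{sec:realzero}

We now show that over rings without singularities at real points it is enough to test in real closed fields.

\begin{Def}
A ring $A$ is \emph{ind-smooth at real primes} if $A_\fp$ is a filtered colimit of smooth $\Q$-algebras for every real prime ideal $\fp$.
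\end{Def}

\begin{Exa}\label{ex:indsmooth}
Every regular local ring containing $\Q$ is such a colimit by Popescu's theorem \cite{Pop}. So is every valuation ring containing $\Q$, by Zariski's local uniformization \cite{Zar}. Thus regular rings and Pr\"ufer domains are ind-smooth at real primes. The property passes from $A$ to $A[x_1,\ldots,x_n]$, because a real prime of the latter ring lies over a real prime of $A$.
\end{Exa}

\begin{Lem}\label{lem:order}
Let $A$ be a regular local ring with real residue field $k$, and let $f=X^d+a_1X^{d-1}+\ldots+a_d\in A[X]$ be a real zero polynomial over $K=\Quot(A)$. Then the reduction of $f$ is a real zero polynomial over $k$. If this reduction is $X^d$, then $a_j\in\fm_A^j$ for all $j$.
\end{Lem}

\begin{proof}
We may assume that $A$ is not a field. The $\fm_A$-adic order defines a discrete valuation $v$ of $K$ whose residue field is purely transcendental over $k$. Every ordering of $k$ extends to this residue field, so the first claim follows from Lemma \ref{lem:specialize}.

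Suppose that all $a_j$ lie in $\fm_A$. The sum $q$ of the squares of the roots of $f$ lies in $\fm_A$ and is nonnegative in every ordering of $K$. Hence it is a sum of squares in $K$. Nonzero sums of squares have even value because the residue field is real, so $v(q)\geq2$. As in the proof of Lemma \ref{lem:specialize}, extend $v$ to a real closure of $K$ such that its valuation ring is convex. Every root $\theta$ of $f$ satisfies $0\leq\theta^2\leq q$ there. Thus $v(\theta)\geq1$, and $v(a_j)\geq j$.
\end{proof}

\begin{Lem}\label{lem:smooth}
Let $A$ be a local ring of a smooth variety over $\Q$, and let $f\in A[X]$ be monic and a real zero polynomial over $K=\Quot(A)$. Then $f$ splits under every homomorphism $\varphi\colon A\to S$ to a real closed Arf ring $S\subseteq V$.
\end{Lem}

\begin{proof}
We use induction on $d=\deg f$. Localizing $A$, we may assume that $\varphi$ is local. Then the residue field of $A$ is real. After a translation of $X$ we have $f=X^d+a_2X^{d-2}+\ldots+a_d$, and we may assume $f\neq X^d$.

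\emph{Case 1: the reduction of $f$ is not $X^d$.} By Lemma \ref{lem:order} it splits over the residue field of $S$. Its roots have sum zero and do not all vanish, so they are not all equal. By Hensel's lemma, $\varphi(f)$ is a product of two nonconstant comaximal monic polynomials. Let $A'$ be the universal $A$-algebra with a factorization $f=gh$ into comaximal monic polynomials of these degrees. It is \'etale over $A$, since the Jacobian determinant of the equations $f=gh$ is, up to sign, the resultant of $g$ and $h$. The map $\varphi$ extends to $A'$. The localization of $A'$ at $\varphi^{-1}(\fm_S)$ is a local ring of a smooth variety. Its field of fractions contains $K$, so $g$ and $h$ are real zero polynomials over that field. By induction $\varphi(g)$ and $\varphi(h)$ split.

\emph{Case 2: the reduction of $f$ is $X^d$.} Put $m=d!$ and
\[
 I(f)=(a_2^{m/2},\ldots,a_d^{m/d})\neq0.
\]
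By Lemma \ref{lem:order} we have $I(f)\subseteq\fm_A^m$. Choose a smooth variety $Y_0$ having $A$ as a local ring and an ideal sheaf $\cI_0$ with stalk $I(f)$, and fix a sequence of blow-ups as in Theorem \ref{thm:hironaka}.

Let $L\subseteq A$ be the stalk of $\cL_0$. Either $L=A$, or $A/L$ is regular and the associated graded ring of $L$ is a domain. In both cases $I(f)\subseteq L^m$ implies $a_j\in L^j$ for all $j$. If $\varphi(L)=0$, then $\varphi(f)=X^d$ and we are done. Otherwise choose $x\in L$ with $\varphi(L)V=\varphi(x)V$. Then $\varphi$ extends to a homomorphism
\[
 A[L/x]\to S_1=(S:\varphi(x)),
\]
and $f_1=x^{-d}f(xX)$ has coefficients in $A[L/x]$. It suffices to show that $\varphi(f_1)$ splits over $S_1$, which is clear if $S_1=V$. If $S_1\neq V$, let $A_1$ be the localization of $A[L/x]$ at the preimage of $\fm_{S_1}$. This is a local ring of $Y_1$, the stalk of $\cI_1$ there is $x^{-m}I(f)A_1=I(f_1)$, and $f_1$ is a real zero polynomial over $K$ with vanishing second coefficient.

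If $f_1$ falls under Case 1, we are done. If not, we repeat the step with the next blow-up of the fixed sequence. This ends at the latest on $Y_r$, where $I(f_r)$ has order less than $m$ and Case 2 cannot occur.
\end{proof}

\begin{Thm}\label{thm:regular}
Let $A$ be ind-smooth at real primes. Then every real zero polynomial $f\in A[X]$ divides the characteristic polynomial of a symmetric matrix over $A$.
\end{Thm}

\begin{proof}
Let $\varphi\colon A\to S$ be a homomorphism to a real closed Arf ring. It factors through $A_\fp$ for the real prime $\fp=\varphi^{-1}(\fm_S)$. Write $A_\fp$ as a filtered colimit of smooth $\Q$-algebras. The polynomial $f$ and the finitely many identities \eqref{eq:certificate} come from one of these algebras $B$, so $f$ is the image of a real zero polynomial over $B$. Lemma \ref{lem:smooth}, applied to the localization of $B$ at the preimage of $\fm_S$, shows that $\varphi(f)$ splits. Now use Theorem \ref{thm:main}.
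\end{proof}

\begin{Cor}
If $A$ is a regular domain or a polynomial ring over a Pr\"ufer domain, then $\fE(A)=A^{\rm Re}$.
\end{Cor}

\begin{proof}
Such a ring is integrally closed. So $A[\theta]=A[X]/(f)$ for the minimal polynomial $f$ of any $\theta\in\bar A$. If $\theta\in A^{\rm Re}$, then $f$ is a real zero polynomial, and Theorem \ref{thm:regular} applies by Example \ref{ex:indsmooth}.
\end{proof}

Let $x=(x_1,\ldots,x_n)$ with $n\geq1$. By a \emph{monic hyperbolic form} over $A$ we mean a real zero polynomial $f\in A[x][X]$ that is homogeneous in $x_1,\ldots,x_n,X$. For $A=\Z$ or $A=\R$, Tarski's transfer principle shows that real-rootedness only has to be checked at the points of $\R^n$.

\begin{Cor}\label{cor:hyperbolic}
Let $A$ be a domain that is ind-smooth at real primes. Every monic hyperbolic form $f$ over $A$ divides $\det(X\Id_r-x_1M_1-\ldots-x_nM_n)$ for some $r$ and some $M_j\in\Sym_r(A)$.
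\end{Cor}

\begin{proof}
Let $\Omega\supseteq A[x]$, let $W=Ax_1+\ldots+Ax_n$, and let $\theta\in\Omega$ be a root of $f$. Given a valuation ring $V\supseteq A$ of $\Omega$, choose $j$ with $WV=x_jV$. The ring $B=A[W/x_j]$ is a polynomial ring over $A$, and $\theta/x_j$ is a root of the real zero polynomial $f(x/x_j,X)\in B[X]$. By Theorem \ref{thm:regular} and Example \ref{ex:balanced} it is balanced in $V$ over $B$. By Theorem \ref{thm:localglobal}, $\theta$ is an eigenvalue of a symmetric matrix with entries in $W$. Take the direct sum of these matrices over all roots of $f$, counted with multiplicity. Its characteristic polynomial is divisible by $f$ over $\Omega$, and hence over $A[x]$ because $f$ is monic.
\end{proof}

Since this holds for non-noetherian rings too, a compactness argument bounds the size. Recall that the \emph{Pythagoras number} of a ring is at most $p$ if each of its sums of squares is a sum of $p$ squares.

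\begin{Cor}\label{cor:uniform}
For all $n,d,p\geq1$ there is a number $r=r(n,d,p)$ that works in Corollary \ref{cor:hyperbolic} for all monic hyperbolic forms of degree $d$ over all Pr\"ufer domains whose field of fractions has Pythagoras number at most $p$.
\end{Cor}

\begin{proof}
Suppose not. For each $i\geq1$ choose such a domain $A_i$ with field of fractions $K_i$, and a form $f_i$ for which size $i$ does not suffice. Adding zero blocks shows that no smaller size suffices either. Let $A$, $K$ and $f$ be the ultraproducts of the $A_i$, $K_i$ and $f_i$ with respect to a nonprincipal ultrafilter. Then $K=\Quot(A)$. Being a Pr\"ufer domain is a first order property: for all $a,b$ there is a $u$ such that $b$ divides $ua$ and $a$ divides $(1-u)b$. So $A$ is a Pr\"ufer domain.

We show that $f$ is a real zero polynomial over $K[x]$. By quantifier elimination, the coefficient vectors of those monic forms over a real closed field that are not hyperbolic are described by a finite disjunction of systems
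\[
 h=0,\quad g_1>0,\quad\ldots,\quad g_l>0
\]
with integer polynomials $h,g_j$. Suppose that the coefficient vector $c=(c_i)_i$ of $f$ satisfies one of these systems for some ordering of $K$. For almost all $i$ we have $h(c_i)=0$ and $g_j(c_i)\neq0$. As $f_i$ is hyperbolic, no ordering of $K_i$ makes all $g_j(c_i)$ positive. Hence
\[
 -1=\sum_{\varepsilon\in\{0,1\}^l}s_\varepsilon\,g_1(c_i)^{\varepsilon_1}\cdots g_l(c_i)^{\varepsilon_l},
\]
where each $s_\varepsilon$ is a sum of $p$ squares in $K_i$. Such an identity then holds for $c$ in $K$, which is a contradiction.

Applying Lemma \ref{lem:specialize} to the valuation rings $A_\fp$, we see that $f$ is a monic hyperbolic form over $A$. Corollary \ref{cor:hyperbolic} gives a pencil of some size $r$ for $f$. By \L o\'s's theorem, size $r$ suffices for almost all $f_i$. This contradicts the choice of $f_i$ for $i\geq r$.
\end{proof}

\begin{Rem}
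The case $A=\Z$, $p=4$ is the second corollary of the introduction. For $n=1$ we find that every $\theta\in A^{\rm Re}$ of degree $d$ is an eigenvalue of a symmetric matrix of size $r(1,d,p)$. Kummer's bound \cite{Kum16} is linear in $d$, which we do not prove for $r(1,d,p)$. However, it involves the Pythagoras number of $A$ itself, and, as he points out, this can be infinite for a Dedekind domain even when that of $\Quot(A)$ is finite. Our bound covers these rings. It is also the same for the rings of integers of all number fields, since number fields have Pythagoras number at most four.
\end{Rem}

We conclude with graphs. A \emph{$\Z^n$-periodic graph} is a locally finite simple graph on which $\Z^n$ acts freely with finitely many orbits of vertices. Let $y_1,\ldots,y_m$ represent these orbits. For $\gamma\in\Z^n$ let $H_\gamma$ be the matrix whose $(j,k)$ entry is $1$ if $y_j$ is adjacent to $\gamma+y_k$, and $0$ otherwise. Then $H=\sum_\gamma H_\gamma z^\gamma$ is a matrix over $\Lambda=\Z[z_1^{\pm1},\ldots,z_n^{\pm1}]$. Its characteristic polynomial is the \emph{dispersion polynomial} of the graph, which defines its Bloch variety, see \cite{SS}.

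\begin{Cor}\label{cor:graphs}
A monic $f\in\Lambda[X]$ divides the dispersion polynomial of a connected $\Z^n$-periodic graph if and only if $f(z,X)$ has only real roots whenever $|z_1|=\ldots=|z_n|=1$.
\end{Cor}

\begin{proof}
The condition is necessary because $H(z)$ is Hermitian on the torus. Assume that it holds. Let $*$ be the involution of $\Lambda[i]$ with $i^*=-i$ and $z_j^*=z_j^{-1}$; on matrices we combine it with transposition. Let $A\subseteq\Lambda[i]$ be the subring generated by the elements $c_j=z_j+z_j^{-1}$ and $s_j=i(z_j^{-1}-z_j)$. Then $A\otimes\Q$ is the fixed ring of $*$ in $\Lambda[i]\otimes\Q$. It is the coordinate ring of the product of the circles $c_j^2+s_j^2=4$, a smooth variety whose real points form the torus.

The coefficients of $f$ are real on the torus, so they lie in $A\otimes\Q$, and $f$ is a real zero polynomial over this ring by Tarski's transfer principle. Every real closed Arf ring containing $A$ contains $A\otimes\Q$. By Theorems \ref{thm:regular} and \ref{thm:main} it therefore contains the roots of $f$. These roots are integral over $A$, since $z_j$ and $z_j^{-1}$ are. By Theorem \ref{thm:domain} they lie in $\fE(A)$. So $f$ divides, over $\Lambda[i]$, the characteristic polynomial of a symmetric matrix $M$ over $A$. Write $M=M'+iM''$ with matrices $M',M''$ over $\Lambda$. Since $M^*=M$, the matrix
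\[
 N=\begin{pmatrix}M'&-M''\\M''&M'\end{pmatrix}
\]
over $\Lambda$ satisfies $N^*=N$. It is similar to the direct sum of $M$ and $M'-iM''$, so $f$ divides its characteristic polynomial.

Write $N=N_+-N_-$, where $N_\pm^*=N_\pm$ and all coefficients of $N_\pm$ are nonnegative integers. Adding the same matrix to both, we may assume that in every entry the coefficients of $1,z_1^{\pm1},\ldots,z_n^{\pm1}$ are at least $2$. The matrix
\[
 N'=\begin{pmatrix}N_+&N_-\\N_-&N_+\end{pmatrix}
\]
acts as $N$ on the vectors $(e,-e)$. Choose an even number $q$ larger than all coefficients of $N'$. For $0\leq a<q$ let $R_a$ be the adjacency matrix of a simple $a$-regular graph on $q$ vertices, connected if $a\geq2$. Replace each entry $\sum_\gamma a_\gamma z^\gamma$ of $N'$ by the block $\sum_\gamma R_{a_\gamma}z^\gamma$. The resulting matrix $H$ satisfies $H^*=H$, its coefficients are $0$ or $1$, and $H_0$ has zero diagonal. So it belongs to a $\Z^n$-periodic graph, which is connected by the choice of $N_\pm$ and $R_a$. On vectors that are constant on each block, $H$ acts as $N'$. Hence $f$ divides its characteristic polynomial.
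\end{proof}

\end{document}
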